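\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{AN INFINITE TOWER OF NON-HAKEN HYPERBOLIC 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed hyperbolic 3-manifolds with infinite towers of finite coverings, all of which are non-Haken. In particular, a commensurability class can contain infinitely many non-Haken hyperbolic 3-manifolds. The examples are Dehn fillings of a manifold that is cut into blocks by totally geodesic 3-punctured spheres. We classify the incompressible surfaces in infinitely many coverings at once, by means of a bound of twisting that does not depend on the covering.
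\end{abstract}

\section{Introduction}
\label{section:intro}

This paper concerns incompressible surfaces in the finite coverings of a closed hyperbolic 3-manifold. All 3-manifolds are oriented, and all surfaces in them are properly embedded and two-sided. A surface is \textit{incompressible} if its components are $\pi_1$-injective and none is a sphere. A closed irreducible 3-manifold is \textit{Haken} if it contains a non-empty incompressible surface. We identify a cusped hyperbolic 3-manifold with its compact core, and a punctured sphere with the corresponding compact surface.

Every closed hyperbolic 3-manifold has a Haken finite covering by Agol~\cite{agol2013}, and all further finite coverings of a Haken manifold are Haken. This leaves the question of how long a sequence of coverings can remain non-Haken. Can a hyperbolic 3-manifold have infinitely many non-Haken finite coverings? More generally, can infinitely many non-Haken hyperbolic 3-manifolds be commensurable? To our knowledge both questions have been open.

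A non-Haken manifold is a rational homology sphere. For this weaker property, infinite towers were found by Calegari and Dunfield~\cite{calegari2006} and by Boston and Ellenberg~\cite{boston2006}. It is harder to exclude separating surfaces. The classical families of non-Haken hyperbolic 3-manifolds~\cite{thurston1978,floyd1982,hatcher1985} have bounded Heegaard genus. The following theorem went beyond them.

\begin{thm}[Agol~\cite{agol2003}]
\label{thm:agol}
There are closed irreducible non-Haken 3-manifolds of arbitrarily large Heegaard genus.
\end{thm}

These manifolds are Dehn fillings. The slopes are chosen by Hatcher's theorem on boundary slopes~\cite{hatcher1982}, after the cusped manifold has been fixed. Such a choice gives no control of infinitely many coverings of one filled manifold. We obtain this control, and answer both questions affirmatively.

\begin{thm}
\label{thm:main}
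There are infinitely many closed hyperbolic 3-manifolds $M$ that admit an infinite tower
\[
M = M_0 \longleftarrow M_1 \longleftarrow M_2 \longleftarrow \cdots
\]
in which each map is a regular covering of degree three and every $M_k$ is non-Haken.
\end{thm}

Theorem~\ref{thm:main} follows from a classification of surfaces. Let $E$ be the Euclidean plane, let $\Lambda \subset E$ be a hexagonal lattice, and let $G = \Lambda \rtimes \Z/3\Z$, where the second factor acts by rotations.

\begin{thm}
\label{thm:class}
There are infinitely many closed hyperbolic 3-manifolds $M$ with a connected regular covering $X \to M$ with deck group $G$, and a $\Lambda$-equivariant map $p \colon X \to E$, that satisfy the following condition. For every subgroup $L \subset \Lambda$ of finite index, every connected incompressible surface in $X/L$ is isotopic to the transverse preimage under $p$ of an essential simple closed curve in the torus $E/L$.
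\end{thm}

The model for these theorems is a Seifert manifold over the orbifold $S^2(3,3,3)$ with non-zero Euler number. The Euler number excludes horizontal surfaces. Vertical surfaces are excluded because an essential curve in a hexagonal torus must cross its rotated copy. Our manifolds imitate this behavior, although they are hyperbolic.

Our use of 3-punctured spheres is related to Yoshida's classification of the unions of totally geodesic 3-punctured spheres~\cite{yoshida2017}. His argument uses the facts that a 3-punctured sphere has only six simple geodesics, all of which run between cusps, and that the two ends of an arc of intersection have opposite signs \cite[Section 3.1]{yoshida2017}. Hence intersections can be read from the cusps. We apply the first of these facts to the intersection of an arbitrary incompressible surface with a periodic family of 3-punctured spheres. The intersection with each sphere is determined by three numbers on the cusps. A cancellation of signs then bounds, in each complementary block, the total twisting of the surface around the cusps. If all the filling slopes twist strongly in the same direction, the sum of these bounds forces the surface to miss the filled cores. Only the isomorphism types of the blocks enter the bound, and so one choice of slopes serves for all the coverings.

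Several ingredients are adapted from earlier work. The description of closed surfaces as tubed unions of 3-punctured spheres (Sections~\ref{subsection:block} and \ref{subsection:annuli}) follows the method of Agol~\cite{agol2003}. The cancellation in Lemma~\ref{lem:isotropic} is the normal surface form of Hatcher's intersection lemma~\cite{hatcher1982}. Definiteness plays a similar role for horizontal surfaces in graph manifolds~\cite{neumann2001}. Decompositions along 3-punctured spheres induced by maps to a surface were used by Costantino and Thurston~\cite{costantino2008}.

Lackenby~\cite{lackenby2006} gave conditions, in terms of Property $(\tau)$ and Heegaard splittings, under which a family of coverings contains a Haken manifold. Cooper's question on non-Haken manifolds of large injectivity radius (see \cite[Problem 3.58]{kirby1997} and \cite{calegari2006}) is also related. We do not answer that question, since our towers are not cofinal.

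\section{Description of the manifolds}
\label{section:description}

We first construct a periodic cusped manifold $W$, and then fill its cusps to obtain $X$.

\subsection*{The map to the plane}

Let
\[
E = \{ u \in \R^3 \mid u_1+u_2+u_3 = 0 \}, \quad
\Lambda = E \cap (2\Z)^3, \quad
R(u_1,u_2,u_3) = (u_3,u_1,u_2).
\]
Let $K \subset E$ be the union of the lines $u_j \in \frac12 + \Z$ for $j=1,2,3$. No three of them have a common point, and so $K$ is a 4-valent graph. A face of $K$ is determined by the integers $n_j$ nearest to $u_j$. It is a regular hexagon if $n_1+n_2+n_3=0$, and a regular triangle if $n_1+n_2+n_3=\pm 1$. Every edge lies between a hexagon and a triangle.

Let $\zeta = e^{2\pi i/3}$, and let $S^1 \subset \C$ be the unit circle. We define
\begin{gather*}
\Phi(u,z) = z \prod_{j=1}^{3} \bigl( z - \zeta^j e^{\cos \pi u_j} \bigr), \\
N = \{ (u,z,w) \in E \times S^1 \times \C \mid w^2 = \Phi(u,z) \},
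\end{gather*}
and $p(u,z,w) = u$. The zero set of $\Phi$ is given by $u_j \in \frac12+\Z$ and $z = \zeta^j$. It consists of disjoint curves, one over each line of $K$, and $d\Phi$ has rank two along them. Hence $N$ is a connected smooth 3-manifold, which is a double covering of $E \times S^1$ branched along these curves.

For $u \notin K$, the winding number of $\Phi(u,\cdot)$ is one more than the number of odd $n_j$. Therefore $p^{-1}(u)$ is one circle if $u$ lies in a hexagon, and two circles if $u$ lies in a triangle.

The lattice $\Lambda$ acts on $N$ by translation of $u$. Since $\Phi(Ru,\zeta z) = \zeta \Phi(u,z)$, the map
\[
\rho(u,z,w) = (Ru, \zeta z, \zeta^2 w)
\]
is a diffeomorphism of $N$ of order three. The group $G = \Lambda \rtimes \langle \rho \rangle$ acts properly and cocompactly, and preserves the orientation. The action is free, because an element outside $\Lambda$ moves $z$.

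\subsection*{The blocks}

Around the center of each face $f$, take a round disk $D_f$ of a fixed small radius. Let
\[
W = N \setminus \bigcup_f p^{-1}(\mathrm{int}\, D_f).
\]
There is one boundary torus of $W$ over each hexagon, and there are two over each triangle. Each of them is a circle bundle over some $\partial D_f$. We denote the slope of the fibers by $\mu$.

For an edge $e$ of $K$, let $\delta_e$ be the shortest segment between the disks in the two adjacent faces. Then $P_e = p^{-1}(\delta_e)$ is a double covering of an annulus branched at one point. Hence it is a 3-punctured sphere. Its boundary circles have slope $\mu$, and there is one on each of the three tori over the two faces. The surfaces $P_e$ cut $W$ into \textit{blocks}, one for each vertex of $K$.

\begin{lem}
\label{lem:product}
Each block $Y$ is homeomorphic to $S \times [0,1]$, where $S$ is a 4-punctured sphere. The intersection $Y \cap \partial W$ consists of $\partial S \times [0,1]$ and annular neighborhoods $A_\alpha \subset S \times \{0\}$ and $A_\beta \subset S \times \{1\}$ of two non-peripheral essential simple closed curves $\alpha$ and $\beta$. The curves $\alpha$ and $\beta$ are not isotopic in $S$.
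\end{lem}
\begin{proof}
The region $p(Y)$ is a disk that contains one crossing of two lines. It touches two of the disks $D_f$ in triangles and two in hexagons. Foliate it by arcs $\gamma_t$ for $0 \leq t \leq 1$ that join the two disks in the triangles and cross each line transversally once. Each of $\gamma_0$ and $\gamma_1$ consists of two segments $\delta_e$ and an arc on the boundary of a disk in a hexagon. The two branch curves form a braid in the family of annuli $\gamma_t \times S^1$. Hence $Y$ is a product. Its fiber $S$ is a double covering of an annulus branched at two points, and it has four boundary circles. The parts of $Y$ over the two arcs in the hexagons are $A_\alpha$ and $A_\beta$.

Regard the annulus as a hyperbolic orbifold with two cone points. The curves $\alpha$ and $\beta$ are the full preimages of two curves in this orbifold. Each of the latter separates one boundary circle and one cone point from the others. The two partitions are different, since $\gamma_0$ and $\gamma_1$ cross the lines in opposite orders. Thus $\alpha$ and $\beta$ are isotopic to the preimages of distinct closed geodesics.
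\end{proof}

\begin{lem}
\label{lem:hyperbolic}
The manifold $W/G$ has a hyperbolic structure of finite volume in which the images of the $P_e$ are totally geodesic.
\end{lem}
\begin{proof}
The curves $\alpha$ and $\beta$ fill $S$. Hence the pared manifold $(Y, Y \cap \partial W)$ is acylindrical. By Thurston's hyperbolization theorem~\cite{morgan1984}, it has a hyperbolic structure of finite volume whose totally geodesic boundary consists of four 3-punctured spheres. Any homeomorphism between totally geodesic 3-punctured spheres is isotopic to an isometry (see \cite{adams1985}). Therefore these structures can be glued.
\end{proof}

\subsection*{The Dehn filling}

We fix a $G$-invariant triangulation of $W$, not necessarily simplicial, with the following properties:
\begin{itemize}
\item the blocks and the surfaces $P_e$ are subcomplexes,
\item each boundary circle of $P_e$ is a single edge, and
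\item each annulus $A$ of $Y \cap \partial W$ consists of two triangles.
\end{itemize}
To obtain one, triangulate the 3-punctured spheres in $W/G$, then the annuli, and extend over the blocks.

Each annulus $A$ has two spanning edges. We name them $a$ and $b$ so that, in either triangle of $A$, the edge in $\partial A$, the edge $a$, and the edge $b$ occur in counterclockwise order on $\partial W$. In other words, $A$ is a square whose vertical sides are identified to $a$, and $b$ is the diagonal from the lower left to the upper right.

A boundary torus $T$ consists of $\ell_T$ annuli, where $\ell_T = 3$ or $6$. Their edges $a$ form a simple closed curve $\lambda$. Orient $\mu$ and $\lambda$ so that $\mu \cdot \lambda = 1$. Then each edge $b$ is homotopic to the corresponding edge $a$ followed by $\mu$.

Let $g$ be a positive integer not divisible by three. Let $X$ be obtained from $W$ by attaching a solid torus $V_T$ to every $T$ along the slope $\lambda + g\mu$. This system of slopes is $G$-invariant.

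\begin{lem}
\label{lem:filling}
The action of $G$ extends to a free action on $X$. The closed manifold $M = X/G$ is hyperbolic for large $g$, and infinitely many manifolds occur in this way.
\end{lem}
\begin{proof}
The stabilizer of a torus $T$ has order one or three. In the latter case it rotates $\partial D_f$ and preserves $\lambda$. Then $\mu$ and $\lambda$ are mapped to $\mu_0$ and $3\lambda_0$, where $\mu_0$ and $\lambda_0$ form a basis of the homology of the quotient torus. The class $3\lambda_0 + g\mu_0$ is primitive. Thus in both cases $\lambda + g\mu$ is mapped to a slope on $\partial(W/G)$. Let $M$ be the Dehn filling of $W/G$ along these slopes. The covering $W \to W/G$ extends to an unbranched covering $X \to M$.

The other assertions follow from Thurston's hyperbolic Dehn surgery theorem~\cite{thurston1978}. Indeed, the volumes are less than that of $W/G$ and converge to it.
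\end{proof}

From now on $g$ is large enough that $M$ is hyperbolic. The meridian of $V_T$ meets $\mu$ once. Hence we can identify $V_T$ with $D_f \times S^1$ so that the projection to $D_f$ extends $p|_T$. This gives a smooth $\Lambda$-equivariant map $p \colon X \to E$, which is a submersion away from the branch curves.

For a subgroup $L \subset \Lambda$ of finite index, we write $X_L = X/L$ and $W_L = W/L$. We use the same symbols for objects in $X$ and their images in $X_L$. Since $X$ is connected, the homomorphism $p_* \colon \pi_1(X_L) \to \pi_1(E/L) = L$ is surjective.

\begin{lem}
\label{lem:free}
The kernel of $p_*$ is a free group.
\end{lem}
\begin{proof}
Choose a linear function $\theta$ on $E$ with $\theta(L) = \Z$ that is not constant on any line of $K$. Then $\theta \circ p$ has non-zero derivative along each branch curve, and it has no critical point elsewhere. Hence it induces a fibration $X_L \to \R/\Z$ with connected fiber. The kernel of $p_*$ is a subgroup of infinite index in the fundamental group of the fiber.
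\end{proof}

\section{Proof of the classification}
\label{section:proof}

In this section we prove Theorem~\ref{thm:class}, except for one estimate that is postponed to Section~\ref{section:twisting}. Fix $L$ and a connected incompressible surface $F \subset X_L$. We write $F' = F \cap W_L$. By Lemma~\ref{lem:hyperbolic}, the manifold $W_L$ is irreducible, its boundary is incompressible, and every incompressible annulus in it is parallel to the boundary.

\subsection{Intersection with the 3-punctured spheres}
\label{subsection:intersection}

A \textit{$\mu$-annulus} is an embedded annulus in $W_L$ whose interior is disjoint from $F'$, and whose boundary consists of a curve of slope $\mu$ in $\partial W_L \setminus F'$ and a non-peripheral curve in $F'$.

\begin{lem}
\label{lem:position}
After an isotopy of $F$, the following conditions hold.
\begin{itemize}
\item[(i)] Each $F \cap V_T$ is either a union of meridian disks or a union of annuli with boundary slope $\mu$. It may be empty.
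\item[(ii)] The surface $F'$ is incompressible and $\partial$-incompressible, and all its components have negative Euler characteristic.
\item[(iii)] There is no $\mu$-annulus.
\end{itemize}
\end{lem}
\begin{proof}
First isotope $F$ to meet the solid tori in meridian disks, as few as possible. The boundary of a compressing disk for $F'$ would bound a disk in $F$ that contains a meridian disk. Since $X_L$ is irreducible, we could then reduce the number of meridian disks. Hence $F'$ is incompressible. It is connected, and $\chi(F') \leq \chi(F) < 0$.

If there is a $\mu$-annulus, push $F$ along it into the solid torus. This solid torus contains no meridian disk of $F$, because a curve of slope $\mu$ on its boundary misses $F$. The move cuts $F'$ along an essential non-peripheral curve, and creates one annulus in the solid torus. Thus $F'$ remains incompressible, and its components still have negative Euler characteristic. The move preserves $\chi(F')$ and adds two boundary circles. Since there are at most $3|\chi(F')|$ boundary circles, the process stops.

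Finally, in an irreducible manifold bounded by tori, a connected incompressible surface of negative Euler characteristic is $\partial$-incompressible.
\end{proof}

Let $h_T$ denote the number of meridian disks in $F \cap V_T$. The isotopies used below preserve $W_L$, and hence preserve the conditions (i)--(iii).

\begin{lem}
\label{lem:arcs}
After an isotopy, each $F' \cap P_e$ consists of essential arcs of $P_e$. A boundary circle of $P_e$ on a torus $T$ contains exactly $h_T$ endpoints.
\end{lem}
\begin{proof}
Isotope $\partial F'$ to meet the circles of $\partial P_e$ minimally. This gives the second assertion. Subject to this, minimize the number of components of $F' \cap \bigcup_e P_e$. The usual innermost disk and outermost arc arguments show that every component is essential in $P_e$.

Assume that some component is a circle. An essential circle in a 3-punctured sphere is parallel to a boundary circle, and no arc can end on that boundary circle. Take the nearest such circle, and let $A \subset P_e$ be the annulus between it and the boundary. By (iii), the circle cuts an annulus $A'$ off $F'$. The annulus $A \cup A'$ is parallel to $\partial W_L$ through a solid torus. By (ii), the rest of $F'$ lies outside this solid torus. Pushing $A'$ across it reduces the intersection, which is a contradiction.
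\end{proof}

The following proposition is the only place where the direction of the filling slopes matters. We will prove it in Section~\ref{section:twisting}.

\begin{prop}
\label{prop:vertical}
There is a constant $g_0$, independent of $L$ and $F$, such that $g \geq g_0$ implies $h_T = 0$ for every $T$.
\end{prop}

We assume that $g \geq g_0$ in the rest of this section and in Section~\ref{section:tower}. Then $F'$ is disjoint from all the $P_e$ by Lemma~\ref{lem:arcs}, and its boundary circles have slope $\mu$.

\subsection{The surfaces in a block}
\label{subsection:block}

\begin{lem}
\label{lem:parallel}
Every component of $F'$ is parallel to some $P_e$.
\end{lem}
\begin{proof}
Let $Y = S \times [0,1]$ be a block. We use Waldhausen's theorem \cite[Proposition 3.1]{waldhausen1968}: a connected incompressible surface in a product of a surface and an interval, whose boundary lies in one end, is parallel to a subsurface of that end. Boundary circles on the vertical annuli can be moved to either end.

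In particular, a component of $F'$ that lies between some $P_e$ and a parallel copy is again parallel to $P_e$. Remove from $Y$ neighborhoods of all such product regions. This does not change the description in Lemma~\ref{lem:product}. Let $\Sigma$ be the part of $F'$ in the remaining block. We have to show that $\Sigma$ is empty.

No component of $\Sigma$ is closed, since $\pi_1(Y)$ is free. Consider a component that misses $A_\alpha$ or $A_\beta$. By Waldhausen's theorem and (ii), it is parallel to one of the four 3-punctured spheres in $\partial Y$, or it is isotopic to a level $S \times \{t\}$. The first case has been removed. Therefore
\begin{equation}
\label{eq:level}
\text{a component of $\Sigma$ that misses $A_\alpha$ or $A_\beta$ is isotopic to a level.}
\end{equation}

Assume that $\Sigma$ meets $A_\alpha$. Then $\Sigma$ contains an essential arc with both ends in $S \times \{0\}$. Double $Y$ and $\Sigma$ along $S \times \{0\}$. The double of the arc is essential in the doubled surface, but is null-homotopic in $S \times [-1,1]$. By the loop theorem, the doubled surface has a compressing disk. Minimize its intersection with $S \times \{0\}$. An outermost arc then gives a $\partial$-compressing disk $\Delta$ for $\Sigma$ such that $\gamma = \Delta \cap \partial Y$ lies in $S \times \{0\}$.

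The circles of $\partial \Sigma$ in $S \times \{0\}$ are parallel copies of $\alpha$. Since $F'$ is $\partial$-incompressible in $W_L$, the arc $\gamma$ cannot be moved into $A_\alpha$. Hence $\gamma$ is an essential arc in a 3-punctured sphere $P \subset S \times \{0\}$ bounded by an outermost copy $\alpha_1$ of $\alpha$, and both its ends lie on $\alpha_1$.

In $Y$ cut along $\Sigma$, the frontier of a regular neighborhood of $P \cup \Delta$ consists of two annuli. Each of them joins a circle in $\partial S \times [0,1]$ to a curve in $\Sigma$. These two curves and $\alpha_1$ bound a 3-punctured sphere in $\Sigma$, namely a neighborhood of $\alpha_1 \cup (\Delta \cap \Sigma)$. Both curves are peripheral in $\Sigma$ by (iii). Thus the component that contains $\alpha_1$ is a 3-punctured sphere, whose other boundary circles are homotopic into $\partial S$. It misses $A_\beta$, contrary to (\ref{eq:level}).

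Therefore $\Sigma$ misses $A_\alpha$, and all its components are isotopic to levels. If $\Sigma$ is not empty, a vertical annulus from $\alpha \times \{0\}$ to the lowest component is a $\mu$-annulus. This contradicts (iii).
\end{proof}

\subsection{The annuli in the solid tori}
\label{subsection:annuli}

By Lemma~\ref{lem:parallel}, we may assume that $F'$ is the preimage under $p$ of finitely many disjoint segments, each parallel to some $\delta_e$. Their endpoints give marked points on each circle $\partial D_f$. The marked points fall into consecutive groups, one for each edge of $f$.

In a solid torus $V_T = D_f \times S^1$, the surface $F$ consists of annuli whose boundary circles are the fibers over the marked points. After an isotopy fixing $T$, we have $F \cap V_T = c_T \times S^1$. Here $c_T$ is a system of disjoint arcs in $D_f$ that join the marked points in pairs.

\begin{lem}
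\label{lem:uturn}
No arc of $c_T$ joins two points in the same group.
\end{lem}
\begin{proof}
Otherwise an innermost such arc joins two adjacent points in one group. It cuts off a half-disk $H \subset D_f$ that contains no other arc. The two points correspond to components $P \times \{0\}$ and $P \times \{1\}$ of $F'$, which bound a product region $P \times [0,1]$ with interior disjoint from $F$. Let $\gamma \subset P$ be an essential arc with both ends on $T$. The union of $\gamma \times [0,1]$ and two copies of $H$ in $H \times S^1$ is a disk that meets $F$ exactly in its boundary.

This boundary lies in the 4-punctured sphere formed by $P \times \{0,1\}$ and the annulus over the arc. It separates two boundary circles from the other two. Since $F$ is a union of 3-punctured spheres and annuli, this curve is essential in $F$. This contradicts the incompressibility of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
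Let $f$ be a triangle, and let $T$ and $T'$ be the two tori over $f$. The systems $c_T$ and $c_{T'}$ have the same endpoints, which fall into three groups. By Lemma~\ref{lem:uturn}, every arc joins different groups. Such a system in a disk is determined up to isotopy by the sizes of the three groups. Hence we may assume that $c_T = c_{T'}$. Over a hexagon there is only one solid torus.

Therefore $F = p^{-1}(c)$, where $c \subset E/L$ is the closed 1-manifold formed by the segments and the arcs. It is transverse to $K$, and so $p$ is transverse to it. Since $F$ is connected, $c$ is a simple closed curve. If $c$ were null-homotopic, the closed surface group $\pi_1(F)$ would inject into the kernel of $p_*$. This contradicts Lemma~\ref{lem:free}. Thus $c$ is essential. Lemma~\ref{lem:filling} gives infinitely many $M$ with $g \geq g_0$.
\end{proof}

\section{Non-Haken coverings}
\label{section:tower}

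We now divide by the rotation. For an $R$-invariant subgroup $L \subset \Lambda$ of finite index, let
\[
M_L = X / (L \rtimes \langle \rho \rangle).
\]
It is a covering of $M$ of degree $[\Lambda : L]$, and $X_L \to M_L$ is a regular covering of degree three.

\begin{thm}
\label{thm:nonhaken}
The manifold $M_L$ is non-Haken for every $R$-invariant subgroup $L \subset \Lambda$ of finite index.
\end{thm}
\begin{proof}
Assume that $M_L$ contains an incompressible surface. Let $F$ be a component of its preimage in $X_L$. Then $F$ is incompressible, and $\rho(F)$ is either equal to $F$ or disjoint from $F$. In both cases, every loop in $\rho(F)$ has algebraic intersection number zero with $F$.

By Theorem~\ref{thm:class}, the surface $F$ is isotopic to $p^{-1}(c)$ for an essential simple closed curve $c$. Hence the intersection number of $F$ with a loop $\gamma$ is $\pm [c] \cdot p_*\gamma$. By Lemma~\ref{lem:free}, there is a loop $\gamma$ in $F$ with $p_*\gamma = m[c]$ for some $m \neq 0$. The loop $\rho(\gamma)$ lies in $\rho(F)$, and $p_*\rho(\gamma) = mR[c]$. Its intersection number with $F$ is $\pm m\, [c] \cdot R[c]$. This is not zero, since $R$ has no real eigenvector.
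\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L_k = (1-R)^k \Lambda$ and $M_k = M_{L_k}$. The quotient $L_k/L_{k+1}$ has order three, and $R$ acts trivially on it. Hence $L_{k+1} \rtimes \langle \rho \rangle$ is a normal subgroup of index three in $L_k \rtimes \langle \rho \rangle$. Every $M_k$ is non-Haken by Theorem~\ref{thm:nonhaken}.
\end{proof}

Taking $L = (m-nR)\Lambda$, we obtain a non-Haken covering of $M$ of every positive degree $m^2+mn+n^2$.

A group has Property FA if each of its actions on a tree without inversions has a fixed vertex. An action of the fundamental group of a closed irreducible 3-manifold without a fixed vertex yields an incompressible surface~\cite{culler1983}. Thus Theorem~\ref{thm:main} has the following algebraic form.

\begin{cor}
There is a torsion-free cocompact lattice in $\mathrm{PSL}(2,\C)$ with an infinite strictly decreasing sequence of finite index subgroups, all of which have Property FA.
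\end{cor}

\begin{rem}
All the manifolds $M_L$ are covered by $X$, which is not simply connected. Hence their injectivity radii are bounded above, as well as below.
\end{rem}

\section{Bound of twisting}
\label{section:twisting}

It remains to prove Proposition~\ref{prop:vertical}. We record a normal surface by its \textit{weight vector} $x$, where $x_\epsilon$ is the number of points in which it meets the edge $\epsilon$.

Let $x$ and $y$ be arbitrary real functions on the edges. For an oriented triangle $\Delta$ with edges $\epsilon_1, \epsilon_2, \epsilon_3$ in counterclockwise order, we define
\[
\omega_\Delta(x,y) = \sum_{i \in \Z/3\Z} \bigl( x_{\epsilon_i} y_{\epsilon_{i+1}} - x_{\epsilon_{i+1}} y_{\epsilon_i} \bigr).
\]
It changes sign when the orientation of $\Delta$ is reversed.

Fix a block $Y$. Let $q$ be a choice of one type of normal quadrilateral in each tetrahedron of $Y$. Let $U_q$ be the vector space of the real functions on the edges of $Y$ whose restriction to each tetrahedron is a linear combination of the weight vectors of the four normal triangles and the chosen quadrilateral. The weight vector of any normal surface in $Y$ lies in one of the finitely many spaces $U_q$.

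\begin{lem}
\label{lem:isotropic}
For $x,y \in U_q$, we have $\sum_{\Delta \subset \partial Y} \omega_\Delta(x,y) = 0$.
\end{lem}
\begin{proof}
The terms for interior triangles cancel in pairs. Hence it suffices to prove the identity for one tetrahedron. Let $x$ be the weight vector of the normal triangle at a vertex $v$. A face with counterclockwise vertices $v,i,j$ contributes $y_{vi} - y_{vj}$, and the face opposite to $v$ contributes zero. The sum is zero for any $y$. Thus the four normal triangles lie in the kernel of the alternating form. The form therefore vanishes on the space spanned by them and one more vector.
\end{proof}

For each of the six annuli $A$ of $Y \cap \partial W$, let $a$ and $b$ denote its spanning edges as in Section~\ref{section:description}. We define
\[
Q_Y(x) = \sum_{A} \bigl( x_a^2 - x_b^2 \bigr).
\]
Let $\Pi_Y(x)$ be the vector whose entries are the values of $x$ on the edges of the four 3-punctured spheres in $\partial Y$, together with the six differences $x_a - x_b$. We use the maximum norm for it.

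The individual weights $x_a$ and $x_b$ are not bounded in terms of $\Pi_Y(x)$, since a surface may twist around an annulus many times. The next lemma shows that the total twisting $Q_Y$ is nevertheless bounded.

\begin{lem}
\label{lem:bound}
There is a constant $C$ such that
\[
|Q_Y(x)| \leq C \, \|\Pi_Y(x)\|^2
\]
for every block $Y$ and the weight vector $x$ of every normal surface in $Y$.
\end{lem}
\begin{proof}
Let $x,y \in U_q$, and suppose that $\Pi_Y(y) = 0$. Then $y$ vanishes on the 3-punctured spheres, and on each annulus $A$ the values $y_a$ and $y_b$ are a common number $s_A$. The triangles in the 3-punctured spheres contribute zero to the sum in Lemma~\ref{lem:isotropic}. By our naming of $a$ and $b$, each of the two triangles of $A$ contributes $s_A(x_a - x_b)$. Hence
\[
Q_Y(x+y) - Q_Y(x) = 2 \sum_A s_A (x_a - x_b) = 0.
\]
Therefore the restriction of $Q_Y$ to $U_q$ is the pullback of a quadratic form on $\Pi_Y(U_q)$. This gives the inequality on $U_q$. There are finitely many $q$, and finitely many blocks up to the action of $G$.
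\end{proof}

We next compute the same quantity along a cusp.

\begin{lem}
\label{lem:cusp}
Let $x$ be the weight vector of a system of normal curves on a boundary torus $T$. Suppose that it meets each edge of slope $\mu$ in exactly $h$ points. If $h>0$, suppose also that it consists of $h$ curves of slope $\lambda + g\mu$. Then
\[
\sum_{A \subset T} \bigl( x_a^2 - x_b^2 \bigr) = (2g - \ell_T)\, h^2.
\]
\end{lem}
\begin{proof}
If $h=0$, the triangle inequality for normal weights gives $x_a = x_b$. Suppose that $h>0$. Orient the curves so that their union $\sigma$ represents $h(\lambda + g\mu)$. Then $\mu \cdot \sigma = h$, and so $\sigma$ meets each annulus $A$ in $h$ spanning arcs. Orient $a$ and $b$ in the direction of $\lambda$, and let $\tau_a = a \cdot \sigma$ and $\tau_b = b \cdot \sigma$.

A normal spanning arc crosses $a$ and $b$ alternately, and always turns around $A$ in the same direction. Hence all its crossings with $a$ have the same sign. The intersection numbers of two disjoint spanning arcs with $a$ differ by at most one, and so they cannot have opposite signs. Therefore $x_a = |\tau_a|$. Similarly $x_b = |\tau_b|$.

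Since $\tau_b = \tau_a + \mu \cdot \sigma = \tau_a + h$, we have $x_a^2 - x_b^2 = -2h\tau_a - h^2$. The sum of $\tau_a$ over the $\ell_T$ annuli is $\lambda \cdot \sigma = -gh$. The formula follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vertical}]
Put $F'$ in the position given by Lemma~\ref{lem:arcs}. For a block $Y$, let $h_Y$ be the maximum of $h_T$ over the tori $T$ that meet $Y$.

A 3-punctured sphere has six isotopy classes of essential arcs, and four maximal systems of disjoint ones. Fix representatives of these systems in each $P_e$, equivariantly under $G$. Let $c \geq 1$ be an upper bound for the number of times that one of these arcs crosses one edge. Isotope $F'$ near $P_e$ so that $F' \cap P_e$ consists of parallel copies of the arcs of one system. The endpoints slide along $\partial P_e$ during this isotopy, but their number does not change. If $P_e \subset \partial Y$, there are at most $3h_Y/2$ arcs. Hence $F'$ meets each edge of $P_e$ in at most $2ch_Y$ points.

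We now normalize $F'$. By Lemma~\ref{lem:position} (ii), Haken's procedure gives an isotopic normal surface. Each step of the procedure only deletes points of intersection with the edges (see \cite[Section 3.3]{matveev2007}). Let $x$ be the resulting weight vector. An edge of slope $\mu$ on $T$ still has weight $h_T$, since this is the minimum in the isotopy class. Moreover, $|x_a - x_b| \leq h_T$ for each annulus $A \subset T$ by the triangle inequality. Therefore
\[
\|\Pi_Y(x)\| \leq 2c\, h_Y .
\]

Each annulus $A$ lies in exactly one block and exactly one torus. Hence $\sum_Y h_Y^2 \leq \sum_T \ell_T h_T^2$, where the sums are taken over the blocks and the boundary tori of $W_L$. Lemmas~\ref{lem:cusp} and \ref{lem:bound} imply that
\[
\sum_T (2g - \ell_T)\, h_T^2 = \sum_Y Q_Y(x) \leq 4c^2 C \sum_T \ell_T h_T^2 .
\]
Since $\ell_T \leq 6$, this forces every $h_T$ to vanish as soon as $g > 3 + 12c^2C$. The constants $c$ and $C$ depend only on the triangulation of $W/G$.
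\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and \ref{thm:class}.

\begin{thebibliography}{99}

\bibitem{adams1985}
C.~Adams, Thrice-punctured spheres in hyperbolic 3-manifolds, \textit{Trans. Amer. Math. Soc.} 287 (1985), 645--656.

\bibitem{agol2003}
I.~Agol, Small 3-manifolds of large genus, \textit{Geom. Dedicata} 102 (2003), 53--64.

\bibitem{agol2013}
I.~Agol, The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves, and J.~Manning, \textit{Doc. Math.} 18 (2013), 1045--1087.

\bibitem{boston2006}
N.~Boston and J.~Ellenberg, Pro-$p$ groups and towers of rational homology spheres, \textit{Geom. Topol.} 10 (2006), 331--334.

\bibitem{calegari2006}
F.~Calegari and N.~Dunfield, Automorphic forms and rational homology 3-spheres, \textit{Geom. Topol.} 10 (2006), 295--329.

\bibitem{costantino2008}
F.~Costantino and D.~Thurston, 3-manifolds efficiently bound 4-manifolds, \textit{J. Topol.} 1 (2008), 703--745.

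\bibitem{culler1983}
M.~Culler and P.~Shalen, Varieties of group representations and splittings of 3-manifolds, \textit{Ann. of Math.} 117 (1983), 109--146.

\bibitem{floyd1982}
W.~Floyd and A.~Hatcher, Incompressible surfaces in punctured-torus bundles, \textit{Topology Appl.} 13 (1982), 263--282.

\bibitem{hatcher1982}
A.~Hatcher, On the boundary curves of incompressible surfaces, \textit{Pacific J. Math.} 99 (1982), 373--377.

\bibitem{hatcher1985}
A.~Hatcher and W.~Thurston, Incompressible surfaces in 2-bridge knot complements, \textit{Invent. Math.} 79 (1985), 225--246.

\bibitem{kirby1997}
R.~Kirby (ed.), Problems in low-dimensional topology, in \textit{Geometric topology (Athens, GA, 1993)}, Amer. Math. Soc., 1997, 35--473.

\bibitem{lackenby2006}
M.~Lackenby, Heegaard splittings, the virtually Haken conjecture and Property $(\tau)$, \textit{Invent. Math.} 164 (2006), 317--359.

\bibitem{matveev2007}
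S.~Matveev, \textit{Algorithmic topology and classification of 3-manifolds}, second edition, Springer, 2007.

\bibitem{morgan1984}
J.~Morgan, On Thurston's uniformization theorem for three-dimensional manifolds, in \textit{The Smith conjecture}, Academic Press, 1984, 37--125.

\bibitem{neumann2001}
W.~Neumann, Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds, \textit{Algebr. Geom. Topol.} 1 (2001), 411--426.

\bibitem{thurston1978}
W.~Thurston, \textit{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1978--1980.

\bibitem{waldhausen1968}
F.~Waldhausen, On irreducible 3-manifolds which are sufficiently large, \textit{Ann. of Math.} 87 (1968), 56--88.

\bibitem{yoshida2017}
K.~Yoshida, Unions of 3-punctured spheres in hyperbolic 3-manifolds, arXiv:1708.03452.

\end{thebibliography}

\end{document}
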